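# Cusps are dense: boundaries of hyperbolic components in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that geometrically finite maps are dense in the boundary of every hyperbolic component of rational maps or of polynomials, in every degree. If all critical points lie in periodic Fatou components, then geometrically finite maps with a parabolic cycle are already dense. This proves McMullen's conjecture on the density of cusps in the boundary of the central hyperbolic component.

## 1. Introduction

Fix $d\ge2$. Let $\Lambda$ be the space of rational maps of degree $d$, or the space of polynomials of degree $d$. For polynomials we do not count $\infty$ as a critical point.

A map is *geometrically finite* if every critical point in its Julia set has finite orbit. A *cusp* is a geometrically finite map with a parabolic cycle. We call a critical point *free* if it is not attracted to an attracting cycle.

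McMullen proved that cusps are dense in the Bers boundary of Teichmüller space [M1], and raised the analogous problem for rational maps [M2]. Cui and Tan [CT] name this problem, for general hyperbolic components, as a possible application of their pinching theory. For the central component $\mathcal H_d$ of polynomials, which contains $z^d$, it is stated as McMullen's conjecture in [CWY, Conjecture 1.1].

The best previous results are these.

* Density is known in special one-parameter families, through the work of Faught [F], Roesch [R] and Qiu–Roesch–Wang–Yin [QRWY].
* Luo [Lu] classified combinatorially the geometrically finite maps in $\partial\mathcal H_d$.
* Cao–Wang–Yin [CWY] proved that cusps are dense in a subset of $\partial\mathcal H_d$. This subset has full Hausdorff dimension by Gao–Wang–Wang [GWW].

We treat the whole boundary of every component.

**Theorem 1.** *Let $\mathcal H$ be any hyperbolic component of $\Lambda$.*

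*(a) The maps with exactly one free critical point, counted with multiplicity, form an open dense subset of $\partial\mathcal H$.*

*(b) Geometrically finite maps are dense in $\partial\mathcal H$.*

*(c) If all critical points of the maps in $\mathcal H$ lie in periodic Fatou components, then cusps are dense in $\partial\mathcal H$.*

Part (c) applies to $\mathcal H_d$, to the component of $z^d$ among rational maps, and to the shift locus. The proof is local and is unaffected by removing a proper analytic subset. So the theorem also holds in moduli space and in the usual normalized or marked parameter spaces. The hypothesis in (c) cannot be dropped (§7).

One ingredient has independent interest.

**Theorem 2.** *Let $f_t$ be a holomorphic family of rational maps, defined near a closed disc $\overline U\subset\mathbb C$, with a cycle that is attracting for all $t$. Let $v(t)$ be a holomorphic point, and let $\Omega$ be a component of the set of $t\in U$ for which $v(t)$ is attracted to this cycle. Then for almost every $t\in\partial\Omega\cap U$ with respect to harmonic measure, there is $k$ such that*
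$$\liminf_{n\to\infty}\tfrac1n\log\|(f_t^n)'(f_t^k(v(t)))\|>0 .$$

For the complement of the Mandelbrot set this is due to Graczyk–Świątek [GS] and Smirnov [S]. De Thélin–Gauthier–Vigny [DGV] proved an analogue for bifurcation measures in algebraic families.

We also use ideas from four other sources:

* transversality through quadratic differentials (Thurston, Epstein [E], Levin [Le]);
* the closing argument of Przytycki–Zdunik [PZ];
* quadratic-like maps near Misiurewicz parameters [M4];
* Yoccoz's bounded linearization function [Y] and Chéritat's parabolic explosion [Ch].

Derivative norms, distances and discs $D(z,r)$ in the dynamical sphere are spherical. The letters $c,C$ denote positive constants that may change from line to line.

## 2. Reduction to three propositions

Write $f_t$ for the map given by $t\in\Lambda$. Let $U\subset\Lambda$ be open and connected, and let $\Omega\ne U$ be a component of the set of hyperbolic maps in $U$. We write $\partial\Omega$ for the boundary relative to $U$. It is nonempty and contains no hyperbolic map.

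To *shrink* means to replace $U$ by a small connected neighbourhood $U'$ of a point of $\partial\Omega$, and $\Omega$ by a component of $\Omega\cap U'$. The new boundary is a nonempty subset of the old one. To prove the density statements it suffices to find one map of the required kind in $\partial\Omega$ whenever $\Omega\subset\mathcal H$. We may shrink finitely many times.

The set $\partial\Omega$ is not contained in a proper analytic subset of $U$. Otherwise $\Omega$ would be dense, so the periods of attracting cycles would be bounded on $U$. The family would then be $J$-stable [M3, Theorem 4.2], hence hyperbolic throughout $U$.

So we may shrink away from any proper analytic subset. We thereby assume that the critical points $\omega_j$ are simple and holomorphic on $U$, with critical values $v_j$. We also assume that the following are holomorphic on $U$:

* the cycles that are attracting on $\Omega$;
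* three distinct periodic points that are repelling on $\Omega$;
* the critical points of any one prescribed iterate.

**Lemma 3.** *On $\Omega$, the multipliers of the attracting cycles (other than $\infty$ for polynomials) are independent functions. No nontrivial relation $f^m(\omega_i)=f^n(\omega_j)$ holds identically. If two critical orbits are attracted to the same such cycle, the ratio of their Koenigs coordinates is not a function of its multiplier alone.*

*Proof.* The multipliers can be varied independently by the standard quasiconformal deformations; see [MS]. In particular, we may start from a map with no periodic $\omega_j$.

Modify this map quasiregularly in a tiny disc about $\omega_j$, moving $v_j$ to any nearby point. Every orbit visits the disc at most once. So the new map is quasiconformally conjugate to a nearby map in $\Omega$, conformally near the attracting cycles.

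Given two critical points, apply this to one that is not in the orbit of the other. One orbit moves and the other does not. This breaks any given relation between them and changes the ratio of their Koenigs coordinates, with the multiplier fixed. A relation within a single orbit is broken in the same way. ∎

Shrink so that the multipliers $\lambda_i$ satisfy $\lambda_i\ne0$, $d\lambda_i\ne0$ and $d\lambda_i\wedge d\lambda_j\neq0$ for $i\ne j$. Then shrink at a point of $\partial\Omega$ where the fewest $\lambda_i$ have modulus one.

That number is at most one. Otherwise $\partial\Omega$ would lie in a real codimension two submanifold $\{|\lambda_i|=|\lambda_j|=1\}$. Then $\Omega$ would be dense and $|\lambda_i|\le1$ on $U$, contradicting the open mapping theorem. So we may assume that one of two cases holds.

**Case I.** $U$ is a coordinate ball, and all the attracting cycles of $\Omega$ remain attracting on $U$.

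**Case II.** $U=\Delta\times B$ in coordinates $(\lambda,b)$, where $B$ is a ball and $\Delta$ is a small disc centred on the unit circle. Here $\lambda$ is the multiplier of one cycle, called *special*. The other cycles remain attracting on $U$, and $\Omega=\Delta_+\times B$ with $\Delta_+=\Delta\cap\mathbb D$.

Finally, shrink at a point of $\partial\Omega$ with the fewest free critical points. Then each $\omega_j$ is either attracted to an attracting cycle throughout $U$, or free at every point of $\partial\Omega$.

Say that $\omega_j$ *bounds* $\Omega$ if it is free on $\partial\Omega$ although the cycle attracting it on $\Omega$ remains attracting on $U$. In that case $\Omega$ is a component of the open set where $\omega_j$ is attracted to this cycle.

**Proposition A.** *In Case I, at most one critical point bounds $\Omega$. In Case II, none does.*

**Proposition B.** *In Case I, let $\omega$ be the only critical point that bounds $\Omega$. Then $\omega$ is preperiodic for some map in $\partial\Omega$. If $\omega$ lies in a periodic Fatou component for the maps in $\Omega$, then $\partial\Omega$ also contains a map with a parabolic cycle.*

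**Proposition C.** *In Case II, the special cycle attracts only one critical point on $\Omega$.*

*Proof of Theorem 1.* By Propositions A and C, every map in $\partial\Omega$ has exactly one free critical point. This is an open condition on $\partial\mathcal H$, so (a) follows.

If such a map has a parabolic cycle, the parabolic basin contains the free critical point, so the map is a cusp. In Case II we obtain a cusp by taking $\lambda$ to be a root of unity. In Case I, Proposition B gives (b) and (c). ∎

## 3. Brownian paths in parameter space

In this section $U\subset\mathbb C$ and $\Omega$ are as in Theorem 2. Pass to an iterate $F_t$, and conjugate by a Möbius map holomorphic in $t$. We may then assume
$$|F_t(z)|\le |z|/4\quad\text{for }|z|\le4,\tag{3.1}$$
and that $g_n(t)=F_t^n(v(t))$ tends to $0$ on $\Omega$. By *the basin* we mean the full basin of attraction.

Let $G_t$ be the escape-rate function of a holomorphic lift of $F_t$ to $\mathbb C^2$. Put $\Phi_t(z)=G_t(z,1)-\log|z|+C_0$. For large $C_0$,
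$$\Phi_t\ge0,\qquad \Phi_t(z)=\log^+(1/|z|)+O(1).\tag{3.2}$$
The function $G_t$ is jointly pluriharmonic over the basin. So $\Phi_t(g_n(t))$ is superharmonic on $\Omega$.

Start a Brownian motion $X_s$ at $t_*\in\Omega$, and let $\sigma$ be its exit time from $\Omega$. Let $\mathcal E$ be the event $X_\sigma\in U$.

If $\Omega\ne U$, then $\mathbb P(\mathcal E)>0$. Otherwise $U\setminus\Omega$ would be polar, so the functions $\Phi_t(g_n(t))$ would be superharmonic on $U$. By the mean value inequality they would tend to $\infty$ everywhere, giving $\Omega=U$.

We consider only large $n$, so that $|g_n(t_*)|<1$. Put
$$\sigma_n=\sigma\wedge\inf\{s:|g_n(X_s)|\ge1\},\qquad t_0=X_\sigma,\quad F=F_{t_0},\quad z_n=g_n(t_0).$$
The times $\sigma_n$ increase. On $\mathcal E$ we have $|z_n|>4$ and $\sigma_n<\sigma$.

**Lemma 4.**

*(a) Starting from any $t\in\Omega$ with $|g_{n+m}(t)|\ge1$, Brownian motion reaches $\{|g_n|\le1\}$ before leaving $\Omega$ with probability at most $Ce^{-cm}$.*

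*(b) $\mathbb P(\operatorname{diam}X[\sigma_n,\sigma]>e^{-cn})\le Ce^{-cn}$.*

*(c) Fix $t\in\overline U$, and start a spherical Brownian motion $W$ on the unit circle. Let $T$ be its hitting time of $J(F_t)$, and let $T_m$ be the first time that $|F_t^m(W)|\ge1$. Uniformly in $t$, the starting point and $y$,*
$$\mathbb P(\operatorname{diam}W[T_m,T]>e^{-cm})\le Ce^{-cm},\qquad \mathbb P(W_T\in D(y,r))\le Cr^c .$$

*Proof.* (a) Where $|g_k|\ge1$ we have $\Phi_t(g_k)\le C$. Where $|g_{k-m_0}|\le1$ we have $\Phi_t(g_k)\ge m_0\log4-C$. For large $m_0$, the supermartingale inequality bounds the probability of passing from the first set to the second by $1/2$. Iterate, using the strong Markov property.

(b) By (a) and the maximum principle, the Green function of $\Omega$ with pole $t_*$ is at most $Ce^{-ck}$ on $\{|g_k|\ge1\}$. So the expected time spent in this set is at most $Ce^{-ck}$.

Take $k=\lfloor n/2\rfloor$. By (a), the path stays in this set after $\sigma_n$, outside an event of exponentially small probability. By Markov's inequality, $\sigma-\sigma_n$ is exponentially small outside another such event. The usual displacement bound for Brownian motion gives (b).

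(c) Julia sets are uniformly perfect [MR], and the constant is uniform in a compact family. Indeed, suppose an annulus of huge modulus separates a Julia set. By the Schwarz lemma, all forward images of its core curve are short. The common Lipschitz bound and the maximum principle then keep all forward images of the smaller complementary disc small. This is impossible, since that disc meets the Julia set.

Uniform perfectness gives the second estimate, which is the standard bound on harmonic measure. It also gives a uniform bound on $\{|z|=2\}$ for the Green function with pole at the starting point. The proofs of (a) and (b), applied to the functions $z\mapsto F_t^m(z)$, now give the first estimate. ∎

Next we compare the moving dynamics with the dynamics frozen at time $\sigma_n$.

**Lemma 5.** *There are $\delta,c_0>0$ with the following property. Fix $\varepsilon>0$, and let $1\le m\le\delta n$. On $\mathcal E$, outside an event of probability at most $C_\varepsilon e^{-c_\varepsilon m}$:*

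*(i) $\operatorname{diam}g_n(X[\sigma_{n+m},\sigma])\le e^{-c_0m}$;*

*(ii) $D(z_n,e^{-\varepsilon m})$ contains no critical value of $F^m$, and $\|F'(z_n)\|\ge e^{-\varepsilon m}$.*

*Proof.* We may assume that $m$ is large. Condition on the path up to $\sigma_n<\sigma$, and put $F_*=F_{X_{\sigma_n}}$.

By conformal invariance, $g_n(X_s)$ for $\sigma_n\le s\le\sigma$ is a time change of a spherical Brownian motion $W$, started on the unit circle and run until some time $T'$. Extend $W$ independently beyond $T'$. Define $T$ and $T_j$ using $F_*$.

By Lemma 4(b), we may assume that $X$ moves at most $e^{-cn}$ after $\sigma_n$. If $\delta$ is small, the Lipschitz bound then makes $g_{n+j}(X_s)$ and $F_*^j(g_n(X_s))$ exponentially close in $n$, for all $j\le m$. By (3.1), the time $\sigma_{n+m}$ falls between $T_{m-1}$ and $T$ on the clock of $W$. Lemma 4(c) controls $W[T_{m-1},T]$. It remains to control $W[T,T']$ when $T'>T$.

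Put $k=\lfloor m/2\rfloor$, and let $K$ be the component of $\{|F_*^k|\le1\}$ containing the unit disc. It contains $W[0,T_k]$. Outside events of probability $Ce^{-cm}$, the following three statements hold, with $r=e^{-ck}$.

* $\operatorname{dist}(W_T,K)\le r$. This is Lemma 4(c).
* After time $T$, the path $W$ hits $K$ before leaving $D(W_T,\sqrt r)$. This is Beurling's estimate, since $K$ is a continuum of definite diameter.
* $W[T,T']$ misses $K$. A visit would give $|g_{n+k+1}(X_s)|<1$ for some $s\ge\sigma_{n+m}$, so Lemma 4(a) applies.

Thus $g_n(X[\sigma_{n+m},\sigma])\subset D(W_T,e^{-cm})$, which proves (i).

Taking $m=\lfloor\delta n\rfloor$ gives $\operatorname{dist}(z_n,W_T)\le e^{-cn}$ outside an event of probability $Ce^{-cn}$. Now decrease $\delta$. Then the critical points of $F$ and their first $m$ images lie within $e^{-cn}$ of the corresponding $O(m)$ points for $F_*$. The latter points are determined at time $\sigma_n$, so the second estimate of Lemma 4(c) applies to each of them. Since $\|F'(z)\|\ge c\operatorname{dist}(z,\operatorname{Crit}F)^C$, this gives (ii). ∎

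**Proposition 6.** *Almost surely on $\mathcal E$, if no $z_k$ is critical, there are $\chi,C>0$ and a set $\mathcal N\subset\mathbb N$ of positive upper density such that:*

*(T1) $\operatorname{diam}X[\sigma_n,\sigma]\le Ce^{-\chi n}$ for all $n$;*

*(T2) $\|(F^{n-k})'(z_k)\|\ge e^{\chi(n-k)-C\sqrt n}$ for $0\le k\le n$;*

*(T3) $\|(F^m)'(z_{n-m})\|\,\|F'(z_{n-m})\|\ge C^{-1}e^{\chi m}$ for $n\in\mathcal N$ and $1\le m\le n$;*

*(T4) $\operatorname{diam}g_n(X[\sigma_{n+m},\sigma])\le Ce^{-\chi m}$ for $n\in\mathcal N$ and $0\le m\le\chi n$.*

*Proof.* (T1) follows from Lemma 4(b) and the Borel–Cantelli lemma.

Take $\varepsilon=c_0/4$ and halve $\delta$. Suppose that the conclusions of Lemma 5 hold for both $(n,m)$ and $(n-m,m)$, and that $X$ moves at most $e^{-cn}$ after $\sigma_n$. Then $F^m$ has a univalent inverse branch $\phi$ on $D=D(z_n,e^{-\varepsilon m})$ with $\phi(z_n)=z_{n-m}$. For large $m$, it omits the unit disc.

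The path $g_{n-m}(X[\sigma_n,\sigma])$ ends at $z_{n-m}$ and has diameter at most $e^{-c_0m}$. Its image under $F^m$ starts near the unit circle, so the path is not contained in $\phi(D)$. Koebe's theorem gives $\|\phi'(z_n)\|\le Ce^{-(c_0-\varepsilon)m}$.

Consequently, for some $\chi>0$ and all $m\le\delta n$, the inequalities
$$\|(F^m)'(z_{n-m})\|\min(1,\|F'(z_{n-m})\|)\ge e^{\chi m},\qquad \operatorname{diam}g_n(X[\sigma_{n+m},\sigma])\le e^{-\chi m}\tag{3.3}$$
hold on $\mathcal E$ outside an event of probability $Ce^{-cm}$.

By Borel–Cantelli, (3.3) almost surely holds for all large $n$ and all $\sqrt n\le m\le\delta n$. Cut the orbit into blocks, working backwards from $n$, so that the block ending at $j$ has length $\lceil\sqrt j\rceil$. Each full block expands at rate $\chi$. The incomplete block at $k$ has derivative at least $e^{-C\sqrt n}$, because $\|F'\|$ is bounded above. The finitely many early times contribute a constant. This proves (T2).

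Call $n$ *$m_1$-good* if (3.3) holds for all $m_1\le m\le\delta n$. This fails on a subset of $\mathcal E$ of probability at most $Ce^{-cm_1}$. By Fatou's lemma, the same bound holds for the probability that $\mathcal E$ occurs and the $m_1$-good times have density zero. So almost surely they have positive upper density for some $m_1$.

Let $\mathcal N$ consist of the large $m_1$-good times. Then (T4) is clear. For $m<m_1$, (T3) follows from the case $m=m_1$ and the upper bound on $\|F'\|$. For $m>\delta n$ it follows from (T2), after decreasing $\chi$. ∎

The block argument applies to a tail of the orbit even if an early $z_k$ is critical. This proves Theorem 2.

## 4. Proof of Proposition A

Return to $U\subset\Lambda$. Suppose that $\omega$ bounds $\Omega$, and let $v$ be its critical value. Normalize $F_t$ as in (3.1), and define $g_n$ on all of $U$.

By Lemma 3, choose $t_*\in\Omega$ with no critical relations. Choose a complex line through $t_*$ that meets $\partial\Omega$. In Case II, take a line $\Delta\times\{b\}$. Apply §3 in this line.

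Only countably many of its points have critical relations. So we may fix a path $X$ that satisfies Proposition 6 for every critical point bounding $\Omega$, and whose endpoint $t_0$ has no critical relations. In Case II we may also assume that $\lambda(t_0)$ is Diophantine, so that the special cycle is a Siegel cycle.

Write $f=f_{t_0}$. By (T2), the limit
$$\tau=\lim_{n\to\infty}\frac{dg_n(t_0)}{(F^n)'(z_0)},\qquad\text{that is,}\qquad \tau(\dot f)=\sum_{i\ge0}\frac{\dot f(f^i\omega)}{(f^i)'(v)},\tag{4.1}$$
exists as a linear form on the whole tangent space $T_{t_0}\Lambda$. Put $R_n=\exp(-n^{2/3})$.

**Lemma 7.** *There is $\rho>0$ such that the following holds for large $n\in\mathcal N$. For $|t-t_0|<R_n$ and $1\le m\le n$, the map $F_t^m$ has an inverse branch $\phi_t^{n,m}$ on $D(z_n,\rho)$, holomorphic in $t$. It satisfies $\phi^{n,m}_{t_0}(z_n)=z_{n-m}$ and*
$$\operatorname{dist}(\phi_t^{n,m}(z_n),z_{n-m})\le R_ne^{C\sqrt n},\qquad \|(\phi_t^{n,m})'\|\le Ce^{-\chi m}.$$
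*In a local coordinate at $z_0$, put $\Psi_n(t,w)=v(t)-\phi_t^{n,n}(w)$. Then $d_t\Psi_n=\tau+o(1)$, uniformly for $|t-t_0|<R_n^2$ and $w\in D(z_n,\rho)$.*

*Proof.* We use the following elementary fact. If $a=\|F_t'(z)\|$ and $r\le ca^2$, then $F_t$ has an inverse branch on $D(F_tz,r)$ whose derivative has norm $a^{-1}(1+O(r/a^2))$.

First pull back the point $z_n$ by $F_t$ along the orbit $(z_k)$. Its distance $e_k$ from $z_k$ satisfies
$$e_k\le(1+1/n)(e_{k+1}+CR_n)/\|F'(z_k)\| .$$
By (T2) and downward induction, every step is defined and $e_k\le R_ne^{C\sqrt n}$. The derivatives along the new orbit differ from the old ones by factors $1+O(1/n)$. So the new orbit also satisfies (T3).

Now pull back $D(z_n,\rho)$ along the new orbit. By (T3), the quantity $r/a^2$ at the $m$-th step is $O(\rho e^{-\chi m})$. For small $\rho$, induction gives all the branches, with bounded distortion.

Differentiating $\Psi_n(t,g_n(t))=0$ at $t_0$ shows that $d_t\Psi_n(t_0,z_n)\to\tau$. For $|t-t_0|<R_n$ we have
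$$\Psi_n(t,z_n)=O(R_ne^{C\sqrt n}),\qquad \Psi_n(t,w)-\Psi_n(t,z_n)=O(e^{-\chi n}).$$
Cauchy's estimates give the last assertion. ∎

Using (T4), fix $\ell$ so that $g_n(X[\sigma_{n+\ell},\sigma])\subset D(z_n,\rho/100)$ for large $n\in\mathcal N$. Put
$$t_n=X_{\sigma_{n+\ell}}\in\Omega,\qquad w_n=g_n(t_n).$$
Then $|t_n-t_0|\le Ce^{-\chi n}$. Continuation along $X$ gives $\phi^{n,m}_{t_n}(w_n)=g_{n-m}(t_n)$. In particular, $\Psi_n(t_n,w_n)=0$. Since $|F_{t_n}^\ell(w_n)|=1$, there is a fixed $\eta\in(0,\rho/100)$ such that
$$|F_t^\ell|<2\ \text{ on }D(w_n,\eta)\qquad\text{whenever }|t-t_0|<R_n.\tag{4.2}$$
Pulling these discs back by $\phi^{n,n}_{t_0}$ shows that **the basin has positive upper area density at $v$.**

**Lemma 8.** *The forms $\tau_j$ of the critical points that bound $\Omega$ are linearly independent. In Case II they are independent together with $d\lambda$.*

*Proof.* Suppose that $\sum a_j\tau_j+a_0\,d\lambda=0$, omitting the last term in Case I.

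Let $\mu$ be a smooth Beltrami differential. We require it to vanish near the Siegel cycle in Case II, and near $\infty$ for polynomials. Choose vector fields with $\bar\partial\xi=\mu$ and $\bar\partial\xi_1=f^*\mu$, vanishing at $\infty$ in the polynomial case. Then $\dot f=\xi\circ f-f'\xi_1$ is holomorphic, so it is a tangent vector to $\Lambda$. By (4.1),
$$\tau_j(\dot f)=Q_j(\xi-\xi_1),\qquad\text{where}\quad Q_j(\zeta)=\sum_{i\ge0}\frac{\zeta(f^iv_j)}{(f^i)'(v_j)} .$$
Similarly, $d\lambda(\dot f)=Q_0(\xi-\xi_1)$, where $Q_0$ depends only on $1$-jets along the Siegel cycle. This holds because $\xi_1\circ f-f'\xi_1$ is an infinitesimal holomorphic conjugacy near that cycle.

Thus $Q=a_0Q_0+\sum a_jQ_j$ annihilates every such difference $\xi-\xi_1$. Taking $\mu=0$ shows that it annihilates the allowed holomorphic vector fields. The Cauchy–Pompeiu formula therefore gives $Q(\zeta)=\int q\,\bar\partial\zeta$ for a measurable quadratic differential $q$.

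The coefficients of the $Q_j$ are summable, so $q$ is integrable outside any neighbourhood of the Siegel cycle. Since $\int q\mu=\int q\,f^*\mu$ for all our $\mu$, we have $f_*q=q$ almost everywhere.

Let $S$ be an invariant union of small linearization discs about the Siegel cycle, empty in Case I. Let $D$ be a small forward invariant neighbourhood of the attracting cycles. Put $Y=\widehat{\mathbb C}\setminus(S\cup D)$. Then $f^{-n}Y\subset Y$, and
$$\int_Y|q|\le\int_{f^{-n}Y}|q|\le\int_Y|q|<\infty .$$
So $q=0$ almost everywhere on the attracting basins outside $D$.

Near $v_j$, up to a nonzero constant factor, $q$ is the sum of three terms: $a_j/(z-v_j)$, a bounded function, and the Cauchy transform of a finite measure with no atom at $v_j$. By dominated convergence, the last two terms have $L^1$ norm $o(r)$ on $D(v_j,r)$. By the density statement above, the first term has $L^1$ norm at least $c|a_j|r$ on the part of $D(v_j,r)$ in the basin, for arbitrarily small $r$.

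Hence every $a_j$ vanishes. Then $a_0=0$, since $d\lambda\ne0$. ∎

*Proof of Proposition A.* By Lemma 8, $\tau\neq0$. Let $u\in\ker\tau$. By Lemma 7 and the implicit function theorem, the set $\{\Psi_n(\cdot,w_n)=0\}$ contains a holomorphic disc
$$\theta_n:\{|\zeta|<cR_n^2\}\to U,\qquad \theta_n(0)=t_n,\quad \theta_n'(0)=u+o(1).$$
On this disc $g_n=w_n$, so $\omega$ is attracted by (4.2). Since $\omega$ bounds $\Omega$, the whole disc lies in $\Omega$.

In Case II, $-\log|\lambda\circ\theta_n|$ is positive and harmonic, and is $O(e^{-\chi n})$ at the centre. By Harnack's inequality, its gradient there is $O(e^{-\chi n}R_n^{-2})$, which tends to $0$. Thus $\ker\tau\subset\ker d\lambda$, contradicting Lemma 8.

In Case I, suppose that a second critical point bounds $\Omega$, and mark its data with tildes. On $\Omega$, all the maps $\tilde g_k$ omit our three repelling periodic points. The Schwarz lemma gives
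$$\|(\tilde g_k\circ\theta_n)'(0)\|\le CR_n^{-2}\quad\text{for all }k.$$
Take $k=\lfloor\delta'n\rfloor$ with $\delta'$ small. The second derivatives of $\tilde g_k$ are at most $e^{Ck}$, and $|t_n-t_0|\le Ce^{-\chi n}$. So we may replace $d\tilde g_k(t_n)$ by $d\tilde g_k(t_0)$ with bounded error. We obtain
$$\|(\tilde F^k)'(\tilde z_0)\|\,|\tilde\tau(u)+o(1)|\le C\exp(2n^{2/3}).$$
By (T2), $\tilde\tau(u)=0$. Thus $\ker\tau\subset\ker\tilde\tau$, again contradicting Lemma 8. ∎

## 5. Proof of Proposition B

We keep the notation of §4.

### 5.1. A preperiodic parameter

Pass to a subset of $\mathcal N$ of positive upper density on which both $z_n$ and $w_n$ vary by less than $\eta/2$. There are arbitrarily large $k$ such that this subset contains both $n$ and $n+k$ for infinitely many $n$. Fix a large such $k$, and then take $n$ large.

For $|t-t_0|<R_{n+k}$, put
$$\phi_t=\phi_t^{n,n},\qquad \psi_t=\phi_t^{n+k,k}.$$
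The map $\psi_t$ contracts $D'=D(z_n,\rho/2)$ into $D(z_n,\rho/10)$. Its fixed point is a repelling periodic point of $F_t$.

The path $g_n(X[\sigma_{n+\ell},\sigma_{n+k+\ell}])$ joins $w_n$ to $\psi_{t_{n+k}}(w_{n+k})$. Follow it by the image under $\psi_{t_{n+k}}$ of the segment from $w_{n+k}$ to $w_n$. Call the resulting path $\Gamma:[0,1]\to D'$. In a local coordinate, set
$$\gamma_t(s)=\Gamma(s)+s\,(\psi_t(w_n)-\Gamma(1)).$$
The correction term tends to $0$ as $n\to\infty$. By the definition of $\sigma_{n+k+\ell}$ and by (4.2), we have $|F_t^{k+\ell}|<3$ on $\gamma_t$. So $\gamma_t$ lies in the basin for all our $t$.

Extend it by $\gamma_t(s+1)=\psi_t(\gamma_t(s))$. This gives a path $\gamma_t:[0,\infty]\to D'$, holomorphic in $t$, which lies in the basin except for its repelling periodic endpoint. Put $\alpha_t=\phi_t\circ\gamma_t$.

Choose a unit vector $u'$ with $\tau(u')\ne0$. Restrict to $t=t_n+\zeta u'$ with $|\zeta|<R_{n+k}^2/2$. For each $s\in[0,\infty]$, consider
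$$v(t)-\alpha_t(s)=\Psi_n(t,\gamma_t(s)).$$
Its $\zeta$-derivative is $\tau(u')+o(1)$, and its value at $\zeta=0$ is $O(e^{-\chi n})$. So it has a unique zero $t(s)$. This zero is simple and depends continuously on $s$, and $t(0)=t_n$.

For finite $s$, the point $\omega$ is attracted at $t(s)$, so $t(s)\in\Omega$. At $t(\infty)$ it lands on a repelling cycle, so $t(\infty)\in\partial\Omega$. This proves the first assertion of Proposition B.

### 5.2. An access to the critical point

Now assume that $\omega$ lies in a periodic Fatou component on $\Omega$. From here on, "basin" and "immediate basin" refer to the whole attracting cycle of $f_t$.

The contraction $\phi_t\psi_t\phi_t^{-1}$ preserves grand orbits. Linearize it as $u\mapsto\mu_tu$ in a coordinate $u$ on a small disc about $\alpha_t(\infty)$. On our parameter line, use the $u$-coordinate of $v(t)$ as the new parameter $t$, so that $t(\infty)=0$. Choose a coordinate $z$ centred at $\omega(t)$ in which $f_t$ is
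$$z\mapsto u=z^2+t .$$
Replace $\phi_t$ by $\phi_t\psi_t^j$ for a large $j$, and shift $s$ accordingly. Then $\alpha_t$ lies in the $u$-disc, and $\alpha_t(s+1)=\mu_t\alpha_t(s)$.

**Lemma 9.** *One of the two paths $\pm\sqrt{\alpha_0(s)}$, $0\le s<\infty$, lies in the immediate basin for $f_0$.*

*Proof.* Let $Y$ be a connected neighbourhood of $\gamma_0[0,1]$, compactly contained in $D'$ and in the basin for $f_0$. Let $D$ be a union of small smooth discs about the attracting cycle, with $\overline D\cap Y=\emptyset$. Choose it so that, for small $t$, we have $f_t(\overline D)\subset D$ and the orbits of the other critical points avoid $\partial D$.

Let $K_m(t)$ be the union of those components of $f_t^{-m}(\overline D)$ that meet the cycle. These sets are forward invariant, are upper semicontinuous in $t$, and exhaust the immediate basin.

Take $s_0$ large, and choose $m$ with $\omega\in K_m(t(s_0))$. Let $s_1\in[s_0,\infty)$ be the last time at which $\omega\in K_m(t(s))$. For $s\in(s_1,\infty]$, the map $f^m_{t(s)}$ has no critical point on $\partial K_m(t(s))$. So $K_m(t(s))$ moves by an isotopy on this interval.

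As $s\downarrow s_1$, these sets come arbitrarily close to $\omega$. Otherwise forward invariance would bound $\|(f^m_{t(s)})'\|$ from below on their boundaries. The isotopy would then extend to $s_1$, giving $\omega\notin K_m(t(s_1))$.

Put $\Theta_t=\phi_t\psi_t^{\lfloor s_1\rfloor}$, an inverse branch of some $f_t^N$. Recall that $v(t(s_1))=\alpha_{t(s_1)}(s_1)$. So there are $s'>s_1$ and $y\in K_m(t(s'))$ near $\omega$ such that $f_{t(s')}(y)=\Theta_{t(s')}(w)$, with $w$ near $\gamma_0[0,1]$. Then $f^i_{t(s')}(w)\in\overline D$ for $i=m-1-N$. Here $i\ge0$, because $w\notin\overline D$.

We can continue $w$ to a path $w(s)\in Y$, for $s\in[s',\infty]$, such that $f^i_{t(s)}(w(s))\in\overline D$. If $i$ exceeds a fixed constant, then $f_t^i(Y)\subset D$ and the constant path works. For each of the finitely many other $i$, the set $f_t^{-i}(\overline D)$ moves by an isotopy close to the identity when $t$ is small. That suffices because $s_0$ is large.

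Lift $\Theta_{t(s)}(w(s))$ by $z^2+t(s)$ to a continuous path $y(s)$ starting at $y$. This path stays in $f_{t(s)}^{-m}(\overline D)$, hence in $K_m(t(s))$. So $y(\infty)$ lies in the immediate basin for $f_0$. Its image lies in $\Theta_0(Y)$, which is a connected subset of the basin, lies in the $u$-disc and meets $\alpha_0$. The lemma follows. ∎

Call this path $\beta$. It ends at $\omega$.

### 5.3. A parabolic parameter

**A return map.** The closed postcritical set $P$ of $f_0$ is countable and does not contain $\omega$. It meets the Fatou set in a compact set.

By Lemma 9, some point $f_0^i(\gamma_0(s))\notin P$ lies in the Fatou component of $\beta$. Join it to $\omega$ by a path in that component which avoids $P$ and ends with a tail of $\beta$. Lift this path by the appropriate iterate, starting at $\alpha_0(s+j)$. By the shrinking lemma [CT, §2.4], the lift lies in the $u$-disc for large $j$.

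Fix such a $j$. For all small $t$ we obtain the following data:

* a small disc $V$ about $z=0$, and an inverse branch $\Theta_t$ of an iterate of $f_t$ mapping a neighbourhood of $\overline V$ into the $u$-disc;
* a point $\beta_*=\beta(s_*)$ with $\beta[s_*,\infty]\subset V$;
* a path $e_t$ from $\alpha_t(0)$ to $\Theta_t(\beta_*)$, holomorphic in $t$, lying in the basin and in the $u$-disc.

For large $k$ and $\xi\in\overline V$, the equation $t=\mu_t^k\Theta_t(\xi)$ has a unique small solution $t=T_k(\xi)$, by the contraction principle. It is holomorphic in $\xi$. For $\xi\in V$, the map
$$Q_\xi(z)=\Theta_t^{-1}\bigl(\mu_t^{-k}(z^2+t)\bigr),\qquad t=T_k(\xi),$$
is a quadratic-like restriction of an iterate of $f_t$. Its range is $V$ and its critical value is $\xi$. Its domain shrinks to $0$ as $k\to\infty$.

Fix any $S>s_*$. We claim that, for large $k$,
$$T_k(\beta[s_*,S])\subset\Omega.\tag{5.1}$$
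Indeed, solving $t=\mu_t^ke_t(s)$ gives a path from $t(k)\in\Omega$ to $T_k(\beta_*)$. The point $\omega$ is attracted along this path and along $T_k(\beta[s_*,S])$. Since $\omega$ bounds $\Omega$, (5.1) follows.

**An invariant ray.** Extend $\alpha_t$ to negative $s$ in the $u$-plane by its functional equation. It tends to $\infty$ as $s\to-\infty$. The point $\Theta_0(0)$ is in the Julia set, so it misses the closed set $\alpha_0(-\infty,0]\cup e_0$. Hence there is a small $\varepsilon>0$ such that $\Theta_t(\xi)$ misses $\alpha_t(-\infty,0]\cup e_t$ for $|\xi|\le\varepsilon$ and small $t$.

It follows that, for $t=T_k(\xi)$ with $|\xi|\le\varepsilon$, the critical value $u=t$ misses the path $\alpha_t[0,k]\cup\mu_t^ke_t$.

Fix $S$ large, and then take $k$ large. Form a path $\Gamma^0_\xi$ from three consecutive pieces:

1. the path $\beta[s_*,S]$;
2. a short segment from $\beta(S)$ to the nearby preimage of $\alpha_t(S)$;
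3. the lift by $z^2+t$ of $\alpha_t[S,k]\cup\mu_t^ke_t$.

This path lies in $V$ and in the basin, and depends continuously on $\xi$. It joins $\beta_*$ to a $Q_\xi$-preimage of $\beta_*$. Pieces 2 and 3, and the domain of $Q_\xi$, lie in $\{|z|<\varepsilon/2\}$.

Let $\Gamma^{j+1}_\xi$ be the lift of $\Gamma^j_\xi$ by $Q_\xi$ that starts where $\Gamma^j_\xi$ ends. Stop if $\Gamma^j_\xi$ meets the critical value $\xi$. Let $\mathcal R$ be the set of $\xi$ with $|\xi|\le\varepsilon$ for which the process stops.

The point $\omega$ is attracted on $T_k(\mathcal R)$. A point of $\mathcal R$ with $|\xi|=\varepsilon$ must lie on $\beta[s_*,S]$. By (5.1), it corresponds to a parameter in $\Omega$.

**Monodromy.** The two fixed points $z_\pm$ of $Q_\xi$ solve $z^2=\mu_t^k(\Theta_t(z)-\Theta_t(\xi))$. On the circle $|\xi|=\varepsilon$,
$$(z_+-z_-)^2=(4+o(1))\,\mu_0^k\,(\Theta_0(0)-\Theta_0(\xi)).$$
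By Rouché's theorem, this holomorphic discriminant has exactly one zero $\xi_0$ in the disc, and the zero is simple. So $\xi_0$ is the only parameter at which $Q_\xi$ has a fixed point of multiplier $1$. A loop about $\xi_0$ exchanges $z_+$ and $z_-$.

Let $\xi\notin\mathcal R\cup\{\xi_0\}$. The paths $\Gamma^j_\xi$ lie in the basin, hence outside the filled Julia set of $Q_\xi$, and they accumulate on its boundary. The postcritical set of $Q_\xi$ either lies in the filled Julia set, or is finite and disjoint from it. In both cases the paths eventually avoid its closure, so their diameters tend to zero.

The limit set of the ray $\bigcup_j\Gamma_\xi^j$ is therefore connected and consists of fixed points. So the ray lands at a fixed point. By the snail lemma [Mi, §16], this point is repelling. It differs from $\xi$, whose only preimage is critical. Hence the ray persists for nearby $\xi$, and its landing point moves continuously. In particular, $\mathcal R\cup\{\xi_0\}$ is compact.

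No Jordan curve about $\xi_0$ in the disc can avoid $\mathcal R$, since the landing point would select one fixed point continuously along it. So $\mathcal R\cup\{\xi_0\}$ contains a continuum $L$ joining $\xi_0$ to the circle $|\xi|=\varepsilon$.

The connected set $T_k(L)$ meets $\Omega$ and contains the parabolic parameter $T_k(\xi_0)\notin\Omega$. So it meets $\partial\Omega$. At all its other points $\omega$ is attracted, so those points are not in $\partial\Omega$. Therefore $T_k(\xi_0)\in\partial\Omega$. This proves Proposition B. ∎

## 6. Proof of Proposition C

Let $p$ be the period of the special cycle, and put $F_t=f_t^p$, where $t=(\lambda,b)$. Move a point of the cycle to $0$, so that $F_t'(0)=\lambda$. For $t\in\Omega$, let $\kappa_t$ be the Koenigs function on the $F_t$-basin of $0$, with $\kappa_t'(0)=1$.

Suppose that the cycle attracts $\omega_1,\dots,\omega_k$, with $k\ge2$. Let $x_j(t)$ be the first point of the orbit of $v_j$ that lies in the $F_t$-basin of $0$. Put
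$$K_j(t)=\kappa_t(x_j)/\lambda,\qquad g_{j,n}=F_t^{n-1}(x_j).$$
Then $\kappa_t(g_{j,n})=\lambda^nK_j$. At each critical point of $F_t$ in the basin, $\kappa_t$ takes one of the values $K_j$.

Let $r(t)$ be the largest radius to which the local inverse $\psi_t$ of $\kappa_t$ extends. By [Mi, Lemma 8.5], $\psi_t$ extends to a homeomorphism of the closed disc into the basin, and the image of the boundary circle contains a critical point of $F_t$. So $r(t)$ is one of the numbers $|K_j(t)|$.

The function $r$ is lower semicontinuous because inverses persist on compact sets. It is upper semicontinuous by Montel's theorem. Since $\kappa_t$ is locally a branched cover depending holomorphically on $t$, the map $\psi_t(w)$ is jointly continuous on $\{|w|\le r(t)\}$.

The identity
$$g_{j,n}(t)=\psi_t(\lambda^nK_j(t))\tag{6.1}$$
holds on any compact subset of $\Omega$ for large $n$. By analytic continuation, it persists along any path on which $|\lambda^nK_j|<r$.

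### Step 1. After shrinking, the $K_j$ are bounded

Define $\Phi_t$ as in §3. The properties (3.2) hold on $U$. Put $h_n=\Phi_t(g_{j,n})$ and $\delta=1-|\lambda|$.

The functions $h_n$ are nonnegative and superharmonic in $\lambda$. On a fixed closed disc in $\Delta_+$ they are at least $cn$ for large $n$, locally uniformly in $b$. Comparison with the harmonic measure of that disc gives $h_n\ge cn\delta$ on $\Delta'\cap\mathbb D$, for a smaller concentric disc $\Delta'$.

So the terms $|g_{j,n}|$ with $n\ge n_1=\lceil C\delta^{-1}\log(1/\delta)\rceil$ are small and have bounded sum. Since $|F_t(z)|\le|\lambda z|(1+C|z|)$ near $0$, we get $|g_{j,n}|\le C|\lambda|^{n-n_1}$ for these $n$. Hence, for all $n$,
$$-h_n-n\log|\lambda|\le C\log(1/\delta).$$

The left side is subharmonic, is bounded above for each $n$, and has boundary values at most $0$ on the unit circle. The right side is integrable on $\partial\Delta'\cap\mathbb D$. The Poisson inequality therefore bounds the left side, independently of $n$, on a still smaller disc. Letting $n\to\infty$ bounds $K_j$.

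### Step 2. Boundary values

Apply the theorems of Fatou and of F. and M. Riesz for a countable dense set of $b$, and use equicontinuity in $b$. For almost every $\lambda_0\in\Delta\cap\partial\mathbb D$, the functions $K_j(\lambda,\cdot)$ then have nontangential limits $K_j^*\not\equiv0$, locally uniformly on $B$.

By Lemma 3, $K_i\,\partial_bK_j-K_j\,\partial_bK_i\not\equiv0$ for $i\ne j$. Applying the Riesz theorem again, we find that for almost every $\lambda_0$,
$$K_i^*/K_j^*\ \text{ is nonconstant on }B\text{ for all }i\ne j.\tag{6.2}$$

Fix such a $\lambda_0$ that is also Diophantine. Shrink $B$ so that the $|K_j^*|$ take values in disjoint compact subintervals of $(0,\infty)$. By continuity, we may relabel so that $r=|K_1|$ for all $b\in B$ and all $\lambda$ in a truncated Stolz angle at $\lambda_0$.

### Step 3. $|K_2^*|<|K_1^*|$

Suppose not. Fix $b$, and put $A=K_2^*/K_1^*$, so that $|A|>1$. Let $n\to\infty$ along a sequence with $\lambda_0^nA\to|A|$, and write $\lambda=\lambda_0e^{-\zeta/n}$. Then
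$$\lambda^nK_2/K_1\longrightarrow|A|e^{-\zeta}$$
locally uniformly on $\operatorname{Re}\zeta>0$. So $\lambda^nK_2-K_1$ has a **simple** zero $\lambda_n$, at which $\zeta$ is close to $\log|A|$.

Fix a point on the radius close to $\lambda_0$. We can join it to $\lambda_n$ by a path on which $|\lambda^nK_2|<r$, except at the endpoint. To do so, follow the radius until $\zeta$ is slightly larger than $\log|A|$. Then pass to the nearby curve on which $\lambda^nK_2/K_1$ is real and increases to $1$.

By (6.1) and continuity, $g_{2,n}=\psi_t(K_1)$ at $\lambda_n$. Since the $|K_j|$ are distinct, $\psi_t(K_1)$ is the critical point on the boundary of the linearization disc. Continue it holomorphically as a critical point $e(\lambda)$ of $F_t$. It is also critical for $\kappa_t$, and $\kappa_t(e)=K_1$. Therefore
$$\lambda^nK_2-K_1=\kappa_t(g_{2,n})-\kappa_t(e)=O\bigl((\lambda-\lambda_n)^2\bigr).$$
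This contradicts simplicity.

### Step 4. The Siegel disc

As $\lambda\to\lambda_0$ radially, the maps $\psi_{\lambda,b}$ form a normal family. They converge on $\{|w|<|K_1^*(b)|\}$ to the normalized linearizer $\psi_b^*$ of $F_{\lambda_0,b}$. We claim that the image of this disc is the whole Siegel disc.

Work in the linearizing coordinate on any compact subdisc of the Siegel disc. There
$$F_{\lambda,b}(w)=\lambda w+(\lambda-\lambda_0)h(w)+O(|\lambda-\lambda_0|^2|w|^2),\qquad h(w)=O(w^2).$$
Since $\lambda_0$ is Diophantine, the equation $l(\lambda_0w)-\lambda_0l(w)=h(w)$ has a holomorphic solution $l=O(w^2)$. In the coordinate $w-(\lambda-\lambda_0)l(w)$, the map becomes $\lambda w(1+O(\delta^2|w|))$ for $\lambda$ on the radius.

Orbits therefore contract at rate $1-\delta/2$, and the Koenigs function is $w(1+O(\delta))$. So the limit of $r(\lambda,b)$ is at least the radius of the subdisc. This proves the claim.

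By Step 3, for some fixed $N$, (6.1) holds for $g_{2,N}$ all along a terminal segment of the radius. We shrink $B$ here if needed. From now on we use the coordinate $w$ defined by $z=\psi_b^*(K_1^*(b)w)$. At $\lambda_0$ the Siegel disc is $\mathbb D$, the map is $w\mapsto\lambda_0w$, and $g_{2,N}$ is the point
$$y(b)=\lambda_0^NK_2^*(b)/K_1^*(b)\in\mathbb D\setminus\{0\}.$$
For $\lambda$ near $\lambda_0$, rescale $w$ by a holomorphic factor equal to $1$ at $\lambda_0$, so that the coordinate of $g_{2,N}$ remains $y(b)$.

We will prove that $y$ is constant. This contradicts (6.2).

### Step 5. Sectors of periodic points

The estimates in this step are uniform on compact subsets of $B\times\mathbb D$.

Choose primitive $q$-th roots of unity $\nu_q$ with $q\to\infty$ and $|\nu_q-\lambda_0|=O(q^{-2})$. Put $\lambda=\nu_qe^{\epsilon/q}$, where $|\epsilon|\le q^{-1/2}$. The parameter lies in $\Omega$ exactly when $\operatorname{Re}\epsilon<0$.

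Write $F_t(w)=\lambda w\exp((\lambda-\lambda_0)h(t,w))$, with $h(t,0)=0$. Since $\lambda-\lambda_0=O(q^{-3/2})$, we have $F_t^i(w)=\lambda_0^iw+o(1)$ for $i\le q$. Unique ergodicity of the rotation gives
$$F_t^q(w)=we^{H(\epsilon,b,w)},\qquad H=\epsilon+(\lambda-\lambda_0)\,o(q)=\epsilon+o(q^{-1/2}).$$
So the equation $H=0$ has a unique solution $\epsilon=E(b,w)$. It is holomorphic and $o(q^{-1/2})$, and $E(b,0)=0$.

At $\epsilon=E(b,w)$, the point $w$ is fixed by $F_t^q$, with multiplier
$$\varrho=1-u\,w\,\partial_wE,\qquad\text{where }u=\partial_\epsilon H .$$
By Cauchy's estimates, both $u$ and $\varrho$ are $1+o(1)$. Both equal $1$ at $w=0$.

Suppose that $\operatorname{Re}E(b,w)<0$. Then the corresponding map lies in $\Omega$. Its attracting periodic points other than $0$ are outside our compact set, so $|\varrho|>1$. Also, $y(b)$ is attracted to $0$ on $\Omega$, so it cannot be periodic there. Hence
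$$\operatorname{Re}E(b,y(b))\ge0.\tag{6.3}$$

Consider the holomorphic vector field
$$u\,\frac{\log\varrho}{\varrho-1}\,w\,\partial_w .$$
It equals $w(1+o(1))\partial_w$ and has eigenvalue $1$ at $0$. So it equals $\zeta\partial_\zeta$ in a coordinate $\zeta=\zeta(b,w)=w(1+o(1))$ that is holomorphic in $b$. In this coordinate,
$$\zeta\,\partial_\zeta E=-\log\varrho .$$
It follows that once $\operatorname{Re}E$ is negative on a ray from $0$, it decreases and stays negative further out.

Fix $b_0\in B$, $s\in(0,1)$ and a small ball $B_0$ about $b_0$. Write $E=a(b)\zeta^M+\cdots$ with $a\not\equiv0$. We have $M\ge q$, since at $\epsilon=0$ the parabolic point has at least $q$ petals. The monotonicity just proved gives
$$\operatorname{Re}E<0\quad\text{on the entire sectors }\{\operatorname{Re}(a(b)\zeta^M)<0\},\tag{6.4}$$
within any prescribed disc $|\zeta|\le s'<1$, for large $q$.

By (6.3), the function $a(b)\zeta(b,y(b))^M$ has nonnegative real part on $B_0$. It is not identically zero. So it has no zeros, and **its argument varies by at most $\pi$ on $B_0$.**

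### Step 6. The function $y$ is constant

At $b_0$, lift the negative real axis by $E$, starting at $w=0$. Since $E$ is bounded and nonconstant, the lift reaches $|w|=s$. We obtain a path $x(\epsilon,b_0)$, for $\epsilon_q\le\epsilon<0$, which lies in $\{|w|\le s\}$ and satisfies $|x(\epsilon_q,b_0)|=s$.

These points are repelling periodic points of maps in $\Omega$. So they continue holomorphically to points $x(\epsilon,b)$ of the sphere, for all $b\in B$. The functions $x(\epsilon,\cdot)$ omit $0$ and our three repelling periodic points. Hence they form a normal family as $q$ and $\epsilon$ vary.

Choose $B_0$ small enough, independently of $q$, that they stay in $|w|\le(1+s)/2$ for $b\in B_0$. There they satisfy $E(b,x(\epsilon,b))=\epsilon$. By Hurwitz's theorem, $x(\epsilon,\cdot)\to0$ on $B_0$ as $\epsilon\to0$.

For $b\in B_0$, the simple curve $\epsilon\mapsto x(\epsilon,b)$ leaves $0$ tangent to one of the $M$ rays $\{a(b)\zeta^M<0\}$. It cannot meet any other of these rays. Otherwise the curve and that ray would bound a Jordan domain with $\operatorname{Re}E\le0$ on its boundary, by (6.4). This domain would contain points near $0$ with $\operatorname{Re}E>0$, contradicting the maximum principle.

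So the continuous branch of $\arg\bigl(-a(b)\zeta(b,x(\epsilon,b))^M\bigr)$ that tends to $0$ with $\epsilon$ stays in $(-2\pi,2\pi)$. Together with Step 5, this shows that
$$\arg\frac{\zeta(b,x(\epsilon_q,b))}{\zeta(b,y(b))}$$
varies by at most $5\pi/M$ on $B_0$.

Let $q\to\infty$, and let $x(b)$ be a subsequential limit of $x(\epsilon_q,b)$ on $B$. Then $x/y$ has constant argument on $B_0$, so it is constant there. Also $|x(b_0)|=s$.

We claim that $x(b)$ lies in the Siegel disc for every $b\in B$. Any attracting cycle on $\{\lambda_0\}\times B$ persists into $\Omega$. So the periods of attracting cycles are bounded on this slice, and the slice is $J$-stable [M3, Theorem 4.2].

Let $\pi(b)$ be a repelling periodic point of the slice. Over any compact ball in $B$, it continues to $\lambda$ near $\lambda_0$. For large $q$, this continuation differs from $x(\epsilon_q,\cdot)$ at $b_0$. It then differs everywhere, because periodic points do not collide in $\Omega$. By Hurwitz's theorem, $x(b)\ne\pi(b)$ for all $b$.

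The motion of every Julia point is a limit of such functions $\pi$. A second application of Hurwitz's theorem shows that $x(b)$ never meets the Julia set. Since it starts in the Siegel disc, it stays there, as claimed.

By the identity theorem, $x/y$ is constant on all of $B$. Since $|x|<1$,
$$s\,|y(b)|<|y(b_0)|\qquad\text{for all }b\in B .$$
Both $s<1$ and $b_0$ were arbitrary. So $|y|$ is constant, and hence $y$ is constant. This contradicts (6.2), proves Proposition C, and completes the proof of Theorem 1. ∎

## 7. The hypothesis in Theorem 1(c) cannot be dropped

Consider $f_a(z)=az^2(1-z)$ for $9/2\le a\le27/4$, with critical points $0$ and $\omega=2/3$. Let $p_a<1/2$ be the smaller positive fixed point. It is repelling, and $[0,p_a)$ lies in the immediate basin of $0$.

The value $f_a^2(\omega)$ equals $2/3$ at $a=9/2$ and $0$ at $a=27/4$. Let $a_0$ be the largest $a$ with $f_a^2(\omega)=p_a$. The maps with $a>a_0$ lie in one hyperbolic component $\mathcal H$ of cubic polynomials, and $f_{a_0}\in\partial\mathcal H$.

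The immediate basin $A$ of $0$ for the postcritically finite map $f_{a_0}$ is a Jordan domain, symmetric about $\mathbb R$. Its real trace ends at $p_{a_0}$, so $\omega\notin\overline A$. Hence $\overline A$ is the filled Julia set of a quadratic-like restriction. This restriction persists for nearby maps $g$. Its filled Julia set is the closed immediate basin $\overline{A_g}$, which varies upper semicontinuously.

For $g\in\mathcal H$ near $f_{a_0}$ we have $g^2(\omega)\in A_g$. So $g^2(\omega)\in\overline{A_g}$ for $g\in\partial\mathcal H$ near $f_{a_0}$. Such a map has no critical point in a parabolic basin. Thus a nonempty open subset of $\partial\mathcal H$ contains no cusp.
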